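\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{corc}{Corollary C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}\newcommand{\VV}{\mathbb V}
\newcommand{\fl}{\mathfrak l}\newcommand{\su}{\mathsf u}\newcommand{\bt}{\mathbf t}
\newcommand{\wh}{\widehat}\newcommand{\half}{\tfrac12}
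\newcommand{\cyc}{\varepsilon_{\rm cyc}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Ver}{Ver}

\title[Hirzebruch--Zagier cycles and anticyclotomic twists]{Hirzebruch--Zagier cycles and anticyclotomic twists of arbitrary infinity type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Bloch--Kato Selmer group of a Hilbert modular form of weights at least two, twisted by a Hecke character of a CM field so as to be conjugate self-dual, vanishes whenever the central $L$-value is nonzero. The CM field, the infinity type, the level and the prime $p$ are arbitrary. This removes all the auxiliary hypotheses from a theorem of Castella and Hsieh and extends it to every totally real field. The proof replaces Heegner cycles by Hirzebruch--Zagier cycles attached to an auxiliary form with complex multiplication.
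\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a CM field with maximal totally real subfield $F$. Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\A_F)$ whose central character $\omega_\pi$ has finite order and whose component at each real place $v$ is a discrete series of weight $k_v\ge2$. We call such a $\pi$ a \emph{cusp form of weight} $k=(k_v)$. Let $\chi$ be a Hecke character of $K$ with
\begin{equation}\tag{SD}\label{SD}
\chi|_{\A_F^\times}=\omega_\pi^{-1}.
\end{equation}
Then $\chi_v(z)=(z/|z|)^{m_v}$ for integers $m_v\equiv k_v\pmod 2$. For a prime $p$ and an isomorphism $\iota:\C\simeq\overline\Q_p$, let $V_{\pi,\chi}$ be the two-dimensional conjugate self-dual representation of $G_K$ with $L(V_{\pi,\chi},s)=L(s+\half,\pi_K\otimes\chi)$. Writing $\Sel$ for the group $H^1_f$ of \cite{BK}, the Bloch--Kato conjecture asserts that
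\begin{equation}\tag{BK}\label{BK}
\operatorname{ord}_{s=1/2}L(s,\pi_K\otimes\chi)=\dim\Sel(K,V_{\pi,\chi}).
\end{equation}
The known approaches to it depend on the set of places at which the character dominates the form,
\[
\Sigma=\{v\mid\infty:\ |m_v|\ge k_v\}.
\]

Castella and Hsieh \cite[Thm.~A]{CH} proved the rank zero case of \eqref{BK} for $F=\Q$ and a newform $f\in S_{2r}(\Gamma_0(N))$ under the following hypotheses: $p\nmid2(2r-1)!N\varphi(N)$; the form $f$ is ordinary at $p$; all primes dividing $pN$ split in $K$; the conductor of $\chi$ is prime to $N$; and the discriminant of $K$ is odd and less than $-3$. In their setting a nonzero central value forces $\Sigma=\{\infty\}$. Our main result needs none of these hypotheses, and it holds for every $F$ and every $\Sigma$.

\begin{thma}
Let $(\pi,\chi)$ satisfy \eqref{SD}. If $L(\half,\pi_K\otimes\chi)\ne0$, then for every prime $p$ and every $\iota$,
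\[
\Sel(K,V_{\pi,\chi})=0.
\]
\end{thma}

Thus $p$ may be $2$, it may be inert or ramified in $K$, and $\pi$ may be supercuspidal above $p$. The form $\pi$ may have complex multiplication, its residual representation is unrestricted, and the $k_v$ need not have the same parity.

\begin{rem}
For $F=\Q$ and $\Sigma=\{\infty\}$, the method of \cite{CH} was extended to non-ordinary forms by Kobayashi \cite{Ko} and to Shimura curves by Magrone \cite{Ma}. Castella and Do \cite{CD} gave another proof using diagonal cycles. In these works $p$ splits in $K$. Certain Hecke characters of biquadratic fields are treated in \cite{Do}. More is known for $\Sigma=\emptyset$, where the central value is a period on a definite quaternion algebra: see \cite{BD,Ne1,Chi,Pe}, and also \cite{KLZ,BS}, which allow twists that are not self-dual when $F=\Q$. The main content of Theorem~A is the range $\Sigma\ne\emptyset$ over a general $F$.
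\end{rem}

In that range Waldspurger's period lives on a Shimura variety of dimension $|\Sigma|$, whose cohomology contains a tensor induction instead of the representation attached to $\pi$. We do not use this variety. We choose a totally real quadratic extension $F'/F$ and a form $\pi'$ over $F'$ with complex multiplication by $KF'$ such that
\begin{equation}\label{factor}
L(s,\pi\times{\rm As}(\pi'))=L(s,\pi_K\otimes\chi)\,L(s,\pi_{K_2}\otimes\chi_2).
\end{equation}
Here $K_2$ is the other CM quadratic extension of $F$ in $KF'$, and $\chi_2$ dominates $\pi$ exactly outside $\Sigma$. The left side then has balanced weights, whatever $\Sigma$ is. When $|\Sigma|$ is even we can make the second factor nonzero at the centre, and we obtain a nonzero period $P$ on a definite quaternion algebra.

For suitable primes $\fl$ there is a Shimura curve, ramified at $\fl$, which maps to a fixed Shimura surface. It gives a Galois cohomology class modulo $p^n$, and an explicit reciprocity law (Theorem~\ref{T:ERL}) expresses the residue of this class at $\fl$ in terms of $P$. All error terms are independent of $\fl$, so we can let $n\to\infty$ without assuming Ihara's lemma or multiplicity one. The classes are geometric and their weights are fixed, which is why no hypothesis at $p$ is needed. The case of odd $|\Sigma|$ is reduced to the even case by a nonvanishing result for quadratic twists (Theorem~\ref{T:twist}).

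\begin{rem}
The use of Hirzebruch--Zagier cycles at inert level raising primes is due to Y.~Liu \cite{YL}, who treated elliptic curves over $\Q$ and over real quadratic fields, building on Bertolini--Darmon \cite{BD}. Our reciprocity law is modelled on his. The idea of splitting a triple product by means of CM forms is taken from \cite{CD}; Peng \cite{Pe} uses endoscopic forms in a similar way. Level raising with bounded error appears in \cite{Ne1}, and limits over auxiliary primes in \cite{Sw}.
\end{rem}

We record two consequences.

\begin{corb}
Let $\Pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_2(\A_K)$, and let $V_\Pi$ be its $p$-adic Galois representation, normalized to have weight $-1$. If $L(\half,\Pi)\neq0$, then $\Sel(K,V_\Pi)=0$.
\end{corb}

\begin{corc}
Fix $\pi$, $K$ and integers $m_v\equiv k_v\pmod2$ such that $|m_v|<k_v$ for an even number of places $v$. Then there are infinitely many $\chi$ of infinity type $(m_v)$ satisfying \eqref{SD} such that $\Sel(K,V_{\pi,\chi})=0$ for all $p$ and $\iota$.
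\end{corc}

We do not prove the converse of Theorem~A, and we obtain no result in analytic rank one.

\subsection*{Notation and definitions}
We fix $p$ and $\iota$, and regard complex embeddings as $p$-adic ones. Coefficients lie in a sufficiently large finite extension $E/\Q_p$ with ring of integers $\cO$; it will not depend on the auxiliary primes $\fl$. A star denotes the linear dual. For a $\Q$-algebra $A$ we put $\wh A=A\otimes\A_f$, and a superscript $(\ell)$ omits the components above $\ell$. Frobenius elements $\Fr_q$ are geometric and correspond to uniformizers $\varpi_q$. We write $c\in G_F$ for a complex conjugation, $\cyc$ for the cyclotomic character, and $\bar X$ for $X_{\bar F}$.

Let $\sigma$ be a cusp form of weight $k$, and let $\chi$ be a Hecke character of a CM quadratic extension $K/F$ with $\chi_v=(z/|z|)^{m_v}$ and $m_v\equiv k_v\pmod 2$. We use the following properties of the semisimple representation $V_{\sigma,\chi}$ (\cite[Thm.~2.1.1]{BLGGT}, \cite{Ca}, or class field theory if $\sigma_K$ is not cuspidal).
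\begin{itemize}
\item[(G)] It is de Rham, with Hodge--Tate weights depending only on $k$ and $m$. At every finite place, including those above $p$, its Weil--Deligne representation is pure of weight $-1$, and its Frobenius semisimplification is the Langlands parameter of $\sigma_K\otimes\chi|\cdot|^{1/2}$.
\end{itemize}
In particular no local $L$-factor has a pole at the centre, so the nonvanishing of a central value does not depend on finitely many Euler factors.

\section{Quaternionic Shimura varieties}

\subsection{Coefficient systems}\label{SS:coeff}
Our auxiliary form may have weights of mixed parity even when $\pi$ does not, so we allow this from the start. A \emph{square root of weight $k$} is a continuous character $\delta:\wh F^\times\to E^\times$ such that
\[
\delta(x)=\prod_{v\mid\infty}v(x)^{(k_v-2)/2}\quad\text{for totally positive }x\in F
\]
(with positive square roots), and such that $x\mapsto\delta(x)^2\prod_vv(x_p)^{2-k_v}$ has finite order.

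Such a character exists. On a small compact open subgroup $U_0$, define $\delta(x)=\prod_vv(x_p)^{(k_v-2)/2}$ by the binomial series. This agrees with the displayed formula on squares of elements of $U_0\cap F^\times_+$. By Chevalley's theorem on units it therefore agrees on $U_1\cap F_+^\times$ for a smaller $U_1$. We then extend from the finite index subgroup $F^\times_+U_1$.

For a quaternion algebra $A/F$, consider the representation of $\wh A^\times$ given by
\[
\cL=\Bigl(\bigotimes_{v\mid\infty}\Sym^{k_v-2}\Bigr)\otimes(\delta\circ\Nm)^{-1},
\]
where the first factor is a representation of $A_p^\times$. On elements of $A^\times$ of totally positive norm, it agrees with the complex representation $\bigotimes_v\Sym^{k_v-2}\otimes\Nm^{1-k_v/2}$ of the identity component of $A_\infty^\times$.

We call a compact open subgroup $U=\prod U_v$ \emph{small} if $U_p$ is a sufficiently deep principal congruence subgroup, $U^{(p)}$ acts trivially on $\cL$, and $\delta(x)^2=\prod_vv(x_p)^{k_v-2}$ on $\Nm(U)$ and on $U\cap\wh F^\times$. We write $\Lambda$ for a $U$-stable lattice in $\cL$.

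If $A$ is totally definite, let $\mathcal A(A,\cL)$ be the space of functions $\phi:A^\times\backslash\wh A^\times\to\cL$ with $\phi(gu)=u^{-1}\phi(g)$ for $u$ in some open subgroup, with the action $(h\phi)(g)=h\,\phi(gh)$. The map $\phi\mapsto(g\mapsto g_\infty^{-1}g_f\phi(g_f))$ identifies it, over $\C$, with the space of automorphic forms of weight $k$.

\subsection{Galois representations}
For a cusp form $\sigma$ of weight $k$ with Satake parameters $t_q(\sigma)$, put
\[
a_q(\sigma)=\delta(\varpi_q)\,({\rm N}q)^{1/2}\tr t_q(\sigma).
\]
For $\chi$ as in (G), the character
\[
x\longmapsto\chi(x)\,\delta({\rm N}_{K/F}x)^{-1}\prod_vv(x_p)^{(k_v-2+m_v)/2}\,\bar v(x_p)^{(k_v-2-m_v)/2}
\]
of $\wh K^\times$ is trivial on $K^\times$. It defines a character $\hat\chi$ of $G_K$.

\begin{lem}\label{L:rho}
There is an absolutely irreducible two-dimensional representation $\rho_\sigma$ of $G_F$ which, at every $q\nmid p$ where $\sigma$ and $\delta$ are unramified, is unramified with $\tr\rho_\sigma(\Fr_q)=a_q(\sigma)$. We have $V_{\sigma,\chi}\simeq\rho_\sigma(1)\otimes\hat\chi$ and $\det\rho_\sigma(c)=-1$. If $(\sigma,\chi)$ satisfies \eqref{SD}, then
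\begin{equation}\label{ver}
\hat\chi\circ\Ver=(\cyc\det\rho_\sigma)^{-1},
\end{equation}
where $\Ver$ is the transfer from $G_F$ to $G_K^{\rm ab}$.
\end{lem}
\begin{proof}
For each CM quadratic extension $K_1/F$ choose $\chi_1$ extending $\omega_\sigma^{-1}$. By (G) and the Chebotarev theorem, the representations $V_{\sigma,\chi_1}(-1)\otimes\hat\chi_1^{-1}$ are Galois invariant and agree over composita. By the patching lemma \cite{So} they are the restrictions of a single $\rho_\sigma$. Its local behaviour at $q$ is read off from a field $K_1$ in which $q$ splits. If $\rho_\sigma$ were reducible, every $V_{\sigma,\chi_1}$ would be a sum of algebraic Hecke characters and no $\sigma_{K_1}$ would be cuspidal, which is absurd. The isomorphism and \eqref{ver} are checked on Frobenius elements. Finally, evaluate \eqref{ver} for $\chi_1$ at $c$ and use $\Ver(c)=c^2=1$.
\end{proof}

\subsection{Curves and surfaces}
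Fix a real place $\tau$ of $F$. Let $F_1$ be $F$ or a totally real quadratic extension of $F$, and put $e=[F_1:F]$. Let $A$ be a division quaternion algebra over $F_1$ whose split real places are those above $\tau$. The Shimura varieties $\Sh_U$ of $A^\times$ are projective of dimension $e$ over $F$. For $U$ small, a coefficient system $\cL$ over $F_1$ defines a lisse sheaf on $\Sh_U$. By Matsushima's formula,
\begin{equation}\label{mats}
\varinjlim_UH^*(\overline{\Sh}_U,\cL)\otimes_E\overline\Q_p=H_{\rm char}\oplus\bigoplus_\sigma\sigma^A_f\otimes R(\sigma).
\end{equation}
Here $H_{\rm char}$ is a sum of characters of $\wh A^\times$ lying in even degrees, $\sigma$ runs over the cusp forms of the given weight that transfer to $A$, and $R(\sigma)$ is a representation of $G_F$ of dimension $2^e$ lying in degree $e$.

For a prime $q\nmid p$ of $F$ at which $F_1$, $A$ and $U$ are unramified, let $T_q$ be the correspondence defined by ${\rm diag}(\varpi_q,1)$, acting trivially on the coefficients. It acts on the $\sigma$-part by $a_q(\sigma)$, where for $e=2$ we put $a_q(\sigma)=\delta(\varpi_q)\,{\rm N}q\,\tr{\rm As}(t_q(\sigma))$.

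\begin{prop}\label{P:trace}
We have $\tr(\Fr_q\mid R(\sigma))=a_q(\sigma)$. Moreover $R(\sigma)^*$ is a twist of $R(\sigma)$ by a character.
\end{prop}
\begin{proof}
For trivial $\cL$ the first assertion is due to Carayol \cite{Car} when $e=1$, and to Langlands and Reimann \cite{Re} when $e=2$; see also \cite[\S5]{Ne2}. The two usual normalizations of the Shimura datum differ by $g\mapsto g/\Nm(g)$, and we use the one for which this holds with $\sigma$ rather than $\sigma^\vee$.

In general, choose a small $U$, unramified at $q$, at which $\sigma$ occurs. Choose an $\cO$-linear combination $h$ of spherical Hecke correspondences away from $p$ that kills all characters and all the other cusp forms in $H^*(\overline{\Sh}_U,\cL)$, and is nonzero on $\sigma$. (For a good prime $w$ of $F_1$, with central operator $S_w$, every character is killed by $T_w^2-({\rm N}w+1)^2S_w$.) Put $\Phi=(2^e\Fr_q-T_q)h$.

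Let $U_n\subset U$ be an open normal subgroup, equal to $U$ away from $p$, that acts trivially on $\Lambda/p^n$. Let $\Gamma$ be the group of the covering $\Sh_{U_n}\to\Sh_U$. Then $\Phi$ is an endomorphism of the perfect complex of $\cO[\Gamma]$-modules $C=R\Gamma(\overline{\Sh}_{U_n},\cO)$. By the case of trivial coefficients, $\gamma\Phi$ has trace zero on $C\otimes E$ for all $\gamma\in\Gamma$. So the Hattori--Stallings trace of $\Phi$, which lies in the free $\cO$-module on the conjugacy classes of $\Gamma$, is zero. Hence $\Phi$ has trace zero on $C\otimes^L_{\cO[\Gamma]}\Lambda/p^n=R\Gamma(\overline{\Sh}_U,\Lambda/p^n)$. Letting $n\to\infty$ gives the first assertion.

For the second, note that $\cL^*$ and $\sigma^\vee$ are twists of $\cL$ and $\sigma$ by finite order characters of $\wh F_1^\times/F_{1,+}^\times$. These are functions on the set of geometric components, and each spans a Galois stable line in $H^0$. Cup product with them identifies the multiplicity space of $\sigma^\vee$ in $H^e(\cL^*)$ with a twist of $R(\sigma)$. Now apply Poincar\'e duality.
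\end{proof}

\section{Twisted triple product periods}

\subsection{An auxiliary character}
\begin{lem}\label{L:nonvan}
Let $K_1/F$ be a CM quadratic extension, and let $n_v\equiv k_v\pmod2$ be integers such that $|n_v|<k_v$ for an even number of real places. Let $w$ be a prime inert in $K_1$ at which $\pi$ is unramified, and let $\lambda$ be a character of $K_{1,w}^\times$ extending $\omega_{\pi,w}^{-1}$. There is a Hecke character $\chi_1$ of $K_1$ satisfying \eqref{SD}, of infinity type $(n_v)$, with $\chi_{1,w}=\lambda$ and $L(\half,\pi_{K_1}\otimes\chi_1)\ne0$.
\end{lem}
\begin{proof}
Let $A\supset K_1$ be the quaternion algebra ramified exactly at the real places with $|n_v|<k_v$. The inverses of the prescribed local characters occur in $\pi^A$ at $w$ and at infinity. Let $\varphi\ne0$ be a corresponding eigenvector. By weak approximation, after translating $\varphi$ away from $w\infty$ we may assume that $\varphi(1)\ne0$. Since $K_1^\times\A_F^\times\backslash\A_{K_1}^\times$ is compact, $\int\varphi\chi_1\ne0$ for some $\chi_1$ satisfying \eqref{SD}, and this $\chi_1$ has the prescribed components. By Waldspurger's theorem (\cite{Wa}, \cite[\S1.4]{YZZ}), a nonzero toric period implies a nonzero central value.
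\end{proof}

From here to the end of \S\ref{SS:even} we assume that
\[
L(\half,\pi_K\otimes\chi)\ne0\quad\text{and}\quad|\Sigma|\text{ is even}.
\]
Put $\VV=\Ind_K^FV_{\pi,\chi}$, and let $\cK_0$ be the extension of $K(\mu_{p^\infty})$ cut out by $\VV$. It is ramified at only finitely many primes. So we can choose a totally real quadratic extension $F'/F$, not contained in $\cK_0$, in which all the ramified primes of $\pi$ split. Let $K'=KF'$, and let $K_2$ be the third quadratic extension of $F$ in $K'$.

Choose a prime $w\nmid p$ that is split in $F'$, inert in $K$, and unramified for $\pi$ and $\chi$. It is inert in $K_2$ and unramified in $\cK_0$. Put $n_v=k_v-2$ for $v\in\Sigma$ and $n_v=k_v$ otherwise. Lemma~\ref{L:nonvan} gives a character $\chi_2$ of $K_2$ of infinity type $(n_v)$, satisfying \eqref{SD}, such that
\begin{equation}\label{chi2}
L(\half,\pi_{K_2}\otimes\chi_2)\ne0\quad\text{and}\quad\chi_2/\chi_2^c\text{ is ramified at }w.
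\end{equation}

\begin{lem}
There is a Hecke character $\psi$ of $K'$, trivial on the identity component of $F'^\times_\infty$, which restricts to $\chi$ on $\A_K^\times$ and to $\chi_2$ on $\A_{K_2}^\times$.
\end{lem}
\begin{proof}
The idele class groups $C_K$ and $C_{K_2}$ meet inside $C_{K'}$ in $C_F$, where $\chi$ and $\chi_2$ agree. So they define a character of $C_KC_{K_2}$. As $F'$ is totally real, the identity component $C^0$ of $C_{F'}$ is uniquely divisible. If $x\in C_KC_{K_2}\cap C^0$, then $x^2={\rm N}_{K'/F'}x\in C_F$. Hence the square root $y\in C^0$ of $x$ is Galois invariant, and $x={\rm N}_{F'/F}y$ lies in the identity component of $C_F$, where $\omega_\pi$ is trivial. Our character therefore extends, trivially on $C^0$, to $C_KC_{K_2}C^0$. The three factors are compact modulo $\R_{>0}$, so this subgroup is closed and the character extends to $C_{K'}$.
\end{proof}

Write $K'_v=\C\times\C$, with $K_v=\{(z,z)\}$ and $K_{2,v}=\{(z,\bar z)\}$. Then $\psi_v$ has exponents $(m_v\pm n_v)/2$, and both are nonzero. So the automorphic induction $\pi'$ of $\psi$ is a cusp form over $F'$, with weights $k'_{v,\pm}=1+|m_v\pm n_v|/2$. One of $|m_v|,|n_v|$ is at most $k_v-2$ and the other is at least $k_v$. Therefore
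\begin{equation}\label{bal}
|k'_{v,+}-k'_{v,-}|\le k_v-2\le k'_{v,+}+k'_{v,-}-4,\qquad k_v+k'_{v,+}+k'_{v,-}\in2\Z.
\end{equation}
The tensor induction of $\Ind_{K'}^{F'}\psi$ to $F$ is $\Ind_K^F\chi\oplus\Ind_{K_2}^F\chi_2$, which gives \eqref{factor}. Also $\omega_\pi\omega_{\pi'}$ is trivial on $\A_F^\times$.

\subsection{The period}\label{SS:period}
Under this condition on the central characters, the theorem of Prasad and Schulze-Pillot (\cite[Thm.~1.1]{PS}; see also \cite{Ic}) says that $L(\half,\pi\times{\rm As}(\pi'))\ne0$ if and only if there is a quaternion algebra $D/F$ such that the integral over $\A_F^\times D^\times\backslash D_\A^\times$ is nonzero on $\pi^D\otimes\pi'^{D'}$, where $D'=D\otimes_FF'$. By \eqref{factor} and \eqref{chi2} such a $D$ exists. For weights satisfying \eqref{bal} there is no invariant trilinear form on $\GL_2(\R)$ \cite[\S9]{Pr}, so $D$ is totally definite.

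Choose a square root $\delta'$ of weight $k'$ over $F'$, and define a square root of weight $k$ over $F$ by
\[
\delta(x)=\delta'(x)^{-1}\prod_vv(x_p)^{(k_v+k'_{v,+}+k'_{v,-}-6)/2}.
\]
Let $\cL$ and $\cL'$ be the resulting coefficient systems. By \eqref{bal} there is a nonzero $\wh D^\times$-invariant pairing $\cL\times\cL'\to E$, unique up to scalar. So there are $\phi\in\pi_f^D\subset\mathcal A(D,\cL)$ and $\phi'\in\pi'^{D'}_f\subset\mathcal A(D',\cL')$ with $\int\langle\phi,\phi'\rangle\ne0$. The space $\pi^D_f$ is spanned by the vectors $(g^{-1}-1)\phi_0$ with $g\in\SL_2(F_w)$. By invariance we may therefore assume that
\begin{equation}\label{aug}
\phi'=(g-1)\phi_0'\quad\text{for some }g\in\SL_2(F_w)\text{ and }\phi_0'\in\pi'^{D'}_f.
\end{equation}

Fix small levels $U\subset U'$ that fix $\phi$ and $\phi'$, and lattices $\Lambda,\Lambda'$ containing their values. Scale the pairing so that it gives a map $\Lambda'\to\Lambda^*$. Then
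\[
P:=\sum_{x\in D^\times\backslash\wh D^\times/U}\langle\phi(x),\phi'(x)\rangle\ne0.
\]
Let $S$ be the set of places above a finite set of rational primes containing $2$ and $p$, outside of which all our fields, algebras, characters and levels are unramified.

\section{Hirzebruch--Zagier classes}

\subsection{The surface}
Let $B'/F'$ be obtained from $D'$ by splitting the two places above $\tau$, and fix an identification $\wh B'=\wh D'$. The algebra $B'$ is a division algebra. This is clear if $F\ne\Q$. If $F=\Q$, then $D$ ramifies at some finite prime; $\pi$ is ramified there, so this prime splits in $F'$. Let $Y$ be the Shimura surface of $B'$ of level $U'$. We take $U'$ so small that, at all primes outside $S$, the integral canonical models of level $U'$ and of deeper level away from that prime are smooth, with \'etale transition maps \cite{Ki,Lo}. Define
\[
W=\phi'\otimes R(\pi')(1)\subset H^2(\bar Y,\cL'(1)),\qquad I=\Ind_K^F\hat\chi,\qquad I_2=\Ind_{K_2}^F\hat\chi_2,
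\]
and put $\rho=\rho_\pi$ and $\VV_2=\Ind_{K_2}^FV_{\pi,\chi_2}$.

\begin{lem}\label{L:W}
We have $W\simeq I\oplus I_2$. Hence $W\otimes\rho(1)\simeq\VV\oplus\VV_2$.
\end{lem}
\begin{proof}
By Proposition~\ref{P:trace}, $W^{\rm ss}\simeq I\oplus I_2$ and $W^*\simeq W\otimes\nu$ for a character $\nu$. Let $\eta$ be the character of $K/F$. By \eqref{chi2}, $I_2$ is irreducible and $I_2\otimes\eta\not\simeq I_2$. Inertia at $w$ acts by scalars on $I$ but not on $I_2$. So $I^*\simeq I\otimes\nu$ and $I_2^*\simeq I_2\otimes\nu$.

Suppose that $I$ is reducible, say $I=\nu_1\oplus\nu_1\eta$. Then $\nu$ is $\nu_1^{-2}$ or $\nu_1^{-2}\eta$. By \eqref{ver} we have $\nu_1^2=\hat\chi\circ\Ver=\hat\chi_2\circ\Ver$, so $I_2^*\simeq I_2\otimes\nu_1^{-2}$. Thus $\nu=\nu_1^{-2}$.

In all cases the constituents $J$ of $W$ are distinct and satisfy $J^*\simeq J\otimes\nu$. An irreducible subrepresentation is therefore also a quotient, and by multiplicity one it is a direct summand. So $W$ is semisimple.
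\end{proof}

\subsection{The classes}
Let $\fl\notin S$ be a prime of $F$ of degree one, with residue characteristic $\ell$. We call it \emph{$n$-admissible} if it is inert in $K$ and in $F'$, and $p^n$ divides both $\ell+1$ and $a_\fl(\pi)$.

Let $B/F$ be obtained from $D$ by changing the invariants at $\tau$ and $\fl$. Let $X$ be its Shimura curve of level $U^{(\fl)}\cO_{B_\fl}^\times$. Since $\fl$ is inert in $F'$, we have $B\otimes_FF'\simeq B'$. By the Skolem--Noether theorem, the resulting embedding $\wh B\to\wh B'=\wh D'$ is conjugate to one that is the inclusion $\wh D^{(\fl)}\subset\wh D'^{(\fl)}$ away from $\fl$ and sends $\cO_{B_\fl}^\times$ into $U'_\fl$. We obtain a finite morphism
\[
i:X\longrightarrow Y
\]
over $F$, which is part of a $\wh D^{(\fl)\times}$-equivariant map of towers. Put $M=H^1(\bar X,\Lambda^*(1))$, and let $\bar M$ be its torsion-free quotient.

The torsion in $M$ and in $H^2(\bar X,\Lambda^*(1))$ has exponent bounded independently of $\fl$. Indeed, there is none if all $k_v=2$. Otherwise, by strong approximation, the exponent is at most that of the invariants of $\cL^*/\Lambda^*$ or the coinvariants of $\Lambda^*$ under the norm one subgroup of $U_p$, and these are finite. Fix $b$ such that $p^b$ kills this torsion and the torsion of $H^2(\bar Y,\Lambda'(1))$. Then
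\[
W_\cO=p^b\cdot\{x\in H^2(\bar Y,\Lambda'(1)):x\otimes1\in W\}
\]
is a Galois stable lattice in $W$, independent of $\fl$.

The group $\SL_2(F_w)$ acts trivially on $H^2$ of the tower of curves, for any of our coefficient systems. So \eqref{aug} shows that $W$ restricts to zero in $H^2(\bar X,i^*\cL'(1))$, and therefore $W_\cO$ restricts to zero in $H^2(\bar X,\Lambda^*(1))$. Also $H^1(\bar Y,\cL')=0$ by \eqref{mats}. The hypercohomology of the complex $[\Lambda'\to i_*\Lambda^*](1)$ on $\bar Y$ thus gives an extension of $G_F$-modules
\[
0\longrightarrow\bar M\longrightarrow\cE\longrightarrow W_\cO\longrightarrow0.
\]
Its class $\kappa_\fl\in H^1(F,\Hom(W_\cO,\bar M))$ is the \emph{Hirzebruch--Zagier class} attached to $\fl$.

\begin{prop}\label{P:local}
\begin{enumerate}
\item The class $\kappa_\fl$ is unramified outside $S\cup\{\fl\}$.
\item Let $v\mid p$. The extension of $E$ by $\Hom(W,\bar M_E)$ defined by $\kappa_\fl$ becomes semistable over a finite extension of $F_v$ that is independent of $\fl$. Its Hodge--Tate weights are bounded independently of $\fl$.
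\end{enumerate}
\end{prop}
\begin{proof}
By Poincar\'e duality, Proposition~\ref{P:trace} and Lemmas~\ref{L:rho} and~\ref{L:W}, the representation $\Hom(W,\bar M_E)$ is a direct sum of representations
\[
(\Ind V_{\sigma,\chi}\oplus\Ind V_{\sigma,\chi_2})^*(1),
\]
where $\sigma$ has weight $k$ and has $U_v$-fixed vectors for $v\ne\fl$. For $v\notin S\cup\{\fl\}$ these are unramified of weight $-1$. The restriction of $\kappa_\fl$ to inertia is then a Frobenius invariant element of $\Hom(W_\cO,\bar M)(-1)$, so it vanishes. This proves (1).

For $v\mid p$, the $\sigma_v$ lie in finitely many inertial classes, independent of $\fl$. So by (G) the assertions of (2) hold for $\Hom(W,\bar M_E)$. A de Rham extension of semistable representations is semistable \cite{Be}. It thus suffices to show that $\Hom(W,\cE_E)$ is de Rham.

We use three results. The stalks of a local system on a Shimura variety attached to an algebraic representation of the adjoint group are de Rham \cite[Thm.~1.2]{LZ}. A local system on a smooth connected variety with one de Rham stalk is de Rham \cite{LZ}. The cohomology of a de Rham local system on a smooth variety is de Rham \cite[Thm.~1.1]{DLLZ}, and by duality so is its cohomology with compact supports.

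The first result applies to $\cL'^{\otimes2}$. Let $H$ be the stalk of $\cL'$ at a closed point $y$, viewed as a representation of an open subgroup of $G_{F_v}$. The local system $\cL'\otimes H$ has de Rham stalks at the Hecke translates of $y$. These meet every component, so $\cL'\otimes H$ is de Rham.

Use $i$ and a projective embedding to view $X$ as a closed subvariety of $Y\times\PP^r$, with complement $Y^\circ$. Since $H^1(\bar Y\times\PP^r,\cL')=0$ and $\cL^*$ is a quotient of $i^*\cL'$, the representation $\cE_E$ is a subquotient of $H^2_c(\bar Y^\circ,\cL'(1))$. Hence $\cE_E\otimes H$ and $W\otimes H$ are de Rham. So is $\Hom(W,\cE_E)\otimes\End(H)$, which contains $\Hom(W,\cE_E)$.
\end{proof}

\section{Explicit reciprocity law}

Fix an $n$-admissible prime $\fl$ and a place of $\bar F$ above it. Models are taken over the Witt vectors of $\overline{\mathbf F}_\ell$, and \emph{infinite level} means the limit over levels away from $\ell$. Let $\cR\subset D$ be the maximal $\Z_{(\ell)}$-order with $\cR_\ell^\times=U_\ell$, and let $\cR'=\cR\otimes_{\cO_F}\cO_{F'}$. We say that a point or curve at infinite level is \emph{attached to} an order if its stabilizer under the Hecke action is the closure of the unit group of that order. These closures are contained in the product of the unit group and the adelic centre.

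\subsection{Reduction of the curve}
By the theorem of \v Cerednik and Drinfeld \cite{BZ,Va}, $X$ has a regular semistable model $\cX$ with formal completion
\[
D^\times\backslash\bigl(\wh\Omega\times\Z\times\wh D^{(\fl)\times}/U^{(\fl)}\bigr).
\]
Here $\wh\Omega$ is Drinfeld's formal upper half plane, and $D^\times$ acts on $\Z$ by the valuation of the norm. This description is Hecke equivariant, and the transition maps are \'etale. The descent datum is the standard one composed with a unit translation of $\Z$, and this translation is the Hecke automorphism given by a uniformizer of $B_\fl$ or its inverse. We use the following consequences.
\begin{itemize}
\item[(X1)] The components of the special fibre $\cX_s$ are projective lines, each containing $\ell+1$ nodes. They are of two types, and adjacent components have different types. Each type is a copy of $D^\times\backslash\wh D^\times/U$. Summing over adjacent components is $T_\fl$, up to a central translation.
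\item[(X2)] At infinite level each type is one Hecke orbit. It contains a component attached to $\cR$, on which $\cR^\times$ acts through the whole of ${\rm PGL}_2(\mathbf F_\ell)$. The adjacent components are attached to other maximal orders of $D$.
\item[(X3)] At every level, $\Fr_\fl$ acts on the dual graph through an $F$-automorphism $\su$ of $X$. It commutes with the Hecke action and exchanges the two types, and $\su^2$ is a central translation.
\end{itemize}

\subsection{Reduction of the surface}
Let $\cY$ be the smooth projective canonical model of $Y$. We use the description of its Goren--Oort strata by Tian and Xiao \cite[\S\S3--6]{TX}.
\begin{itemize}
\item[(Y1)] The special fibre $\cY_s$ contains two smooth Hecke stable divisors $Z_1,Z_2$ that meet transversally. At infinite level the components of each $Z_j$ are projective lines; they form one Hecke orbit, and one of them is attached to $\cR'$. The points of $Z_1\cap Z_2$ form one orbit, and one of them is attached to an Eichler order $\cR_0'\subset\cR'$ of level $\fl\cO_{F'}$.
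\item[(Y2)] After passing to a finite \'etale cover we have $\Omega^1_{\cY_s}=\cN_1\oplus\cN_2$, with numerical equivalences $2Z_1\equiv\ell\cN_2-\cN_1$ and $2Z_2\equiv\ell\cN_1-\cN_2$.
\end{itemize}
Property (Y2) expresses the Kodaira--Spencer isomorphism and the definition of the $Z_j$ by partial Hasse invariants, on a unitary Shimura variety with the same geometric components.

We need an observation on stabilizers. Let $\mathcal S$ be a $\Z_{(\ell)}$-order in $D$ or $D'$, and suppose that $\mathcal S^\times$ stabilizes a component attached to $g\cR'g^{-1}$, with $g\in\wh D'^{(\ell)\times}$. Each $\gamma\in\mathcal S^\times$ is $z\gamma'$ with $z$ central and $\gamma'\in gD'g^{-1}$. If $\gamma$ has nonzero trace, then $z=\tr\gamma/\tr\gamma'\in F'$. These $\gamma$ span $D'$ over $F'$, so $gD'g^{-1}=D'$. Thus:
\begin{equation}\label{stab}
\text{the component is attached to a maximal order of $D'$ normalized by $\mathcal S^\times$.}
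\end{equation}
If $\mathcal S$ is maximal in $D$, this order is $\mathcal S\otimes_{\cO_F}\cO_{F'}$, because $\GL_2(\cO_{F_v})$ fixes only one vertex of the tree of an unramified extension of $F_v$.

\begin{lem}\label{L:Y}
\begin{enumerate}
\item Each component of $Z_j$ has self-intersection $-2\ell$ and canonical degree $2\ell-2$.
\item Every rational curve in $\cY_s$ is contained in $Z_1\cup Z_2$.
\item Identify $\pi_0(Z_1)$ with $D'^\times\backslash\wh D'^\times/U'$ by means of a component attached to $\cR'$. Let $\mathsf T$ be the correspondence from $\pi_0(Z_1)$ to $\pi_0(Z_2)$ given by $Z_1\cap Z_2$. Then $\mathsf T^t\mathsf T$ is the Hecke operator $T_\fl^2S_\fl^{-1}$ of $\GL_2(F'_\fl)$. The same holds with $Z_1$ and $Z_2$ exchanged.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A component $C'\subset Z_1$ meets $Z_2$ in $\ell^2+1$ points, by (Y1). By (Y2), $2(Z_1+Z_2)$ is numerically $\ell-1$ times the canonical class. With $x=C'^2$, adjunction gives $2(x+\ell^2+1)=(\ell-1)(-2-x)$. So $x=-2\ell$.

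(2) Let $\PP^1\to\cY_s$ be birational onto a curve not contained in $Z_1\cup Z_2$. It lifts to the cover in (Y2). The degrees $d_j$ of $\cN_j$ on it satisfy $\ell d_2\ge d_1$ and $\ell d_1\ge d_2$, so they are nonnegative. But the differential is a nonzero map $\cN_1\oplus\cN_2\to\cO_{\PP^1}(-2)$, a contradiction.

(3) Let $C_1',C_2'$ be the components through a point attached to $\cR_0'$. By \eqref{stab}, each is attached to one of the two maximal orders containing $\cR_0'$. Suppose it is the same order. Then $C_1'$ and $C_2'$ meet in $\ell^2+1$ points, and $C_1'+C_2'$ is a connected component of $Z_1\cup Z_2$ with self-intersection $2(\ell-1)^2>0$. At a deep level, its translate by a suitable element of norm one is a disjoint curve on the same connected surface. This contradicts the Hodge index theorem. So the two orders are distinct, and the two projections from $Z_1\cap Z_2$ are the degeneracy maps up to central translations. These translations cancel in $\mathsf T^t\mathsf T$.
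\end{proof}

\subsection{Reduction of the morphism}
\begin{prop}\label{P:map}
The map $i$ extends to $\cX\to\cY$. After naming the types $0,1$ and numbering the $Z_j$ suitably, the following holds. Components of type $0$ map onto components of $Z_1$ with a common degree $e_0\in\{1,2\}$, and the induced map is the natural map $D^\times\backslash\wh D^\times/U\to D'^\times\backslash\wh D'^\times/U'$. Components of type $1$ are contracted or map into $Z_2$.
\end{prop}
\begin{proof}
Let $h$ be the number of components of each type. Then $\deg\omega_X=2h(\ell-1)$. Over $\C$ the map $i$ is uniformized by the diagonal in a product of two half planes, so $\deg i^*\omega_Y=4h(\ell-1)$.

Resolve the rational map $\cX\dashrightarrow\cY$ by blowing up closed points. Each component $C$ of the new special fibre is rational. By Lemma~\ref{L:Y} it is contracted or maps onto a component of $Z_1\cup Z_2$. Let $e_C\ge0$ be the degree of this map, and $r_C\geq1$ the multiplicity of $C$. Computing the degree of $\omega_\cY$ on the special fibre gives
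\begin{equation}\label{count}
\sum_Cr_Ce_C=2h.
\end{equation}
Above each point of indeterminacy lies some $C$ with $e_C\ge1$, so there are at most $2h$ such points. The transition maps of both towers are finite \'etale, so the indeterminacy locus is compatible with change of level and is Hecke stable. If it were nonempty, by (X2) it would meet every component of one type in a nonempty ${\rm PGL}_2(\mathbf F_\ell)$-stable set. As $\ell\ge3$, it would have at least $3h$ points. Hence $i$ extends.

By homogeneity $e_C$ depends only on the type, and \eqref{count} reads $e_0+e_1=2$. We may assume that $e_0\ge1$ and that type $0$ maps to $Z_1$. By \eqref{stab}, a type $0$ component $C$ attached to $\cR$ maps to a component $C'$ attached to $\cR'$. Hecke equivariance now gives the map on double cosets. Suppose that a neighbour of $C$ mapped onto a component of $Z_1$. This component would be $C'$, since $Z_1$ is smooth. But the neighbour is attached to a maximal order different from $\cR$, which contradicts \eqref{stab}.
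\end{proof}

The prime $\fl$ splits in $K_2$, say as $\fl_2\fl_2^c$, and the Satake parameters of $\pi'$ at $\fl$ are $\chi_2(\fl_2)$ and $\chi_2(\fl_2^c)$. Put $\gamma=\hat\chi_2/\hat\chi_2^c$. Then $\mathsf T^t\mathsf T-4\ell^2$ acts on $\phi'$ by
\[
\Delta_\fl=\ell^2\bigl(\gamma(\Fr_\fl)+\gamma(\Fr_\fl)^{-1}-2\bigr).
\]
Let $G_j:H^0(Z_j,\Lambda')\to H^2(\cY_s,\Lambda'(1))=H^2(\bar Y,\Lambda'(1))$ be the Gysin maps, and set
\[
\xi_\fl=p^b\bigl(2\ell\,G_1\phi'+G_2\mathsf T\phi'\bigr).
\]
The map $2\ell G_1+G_2\mathsf T$ is $\wh D'^{(\ell)\times}$-equivariant at infinite level. By strong multiplicity one and Schur's lemma, $\xi_\fl\in W_\cO$. By Lemma~\ref{L:Y}, the degrees of $\xi_\fl$ on the components of $Z_1$ and $Z_2$ are
\begin{equation}\label{deg}
\xi_\fl|_{Z_1}=p^b\Delta_\fl\,\phi',\qquad\xi_\fl|_{Z_2}=0.
\end{equation}

\subsection{The residue at $\fl$}
Let $T\subset\rho$ be a stable lattice with basis $t_1,t_2$, and put $N=\Hom(W_\cO,T^*)$. Fix a generator of $\Z_p(1)$, and let $\varsigma$ be an element of the inertia group at $\fl$ that maps to it. For $\kappa\in H^1(F,N/p^n)$ define $\partial\kappa=\kappa(\varsigma)\in N/p^n$.

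\begin{thm}\label{T:ERL}
There is a nonzero $a\in\cO$, independent of $n$ and $\fl$, with the following property. For every $n$-admissible $\fl$ there are a root of unity $\beta\in\cO$, an integer $\epsilon\in\{\pm1,\pm2\}$, and $G_F$-equivariant maps $\theta_1^\pm,\theta_2^\pm:\bar M\to T^*/p^n$, such that the images $\kappa_j^\pm\in H^1(F,N/p^n)$ of $\kappa_\fl$ satisfy:
\begin{enumerate}
\item $\Fr_\fl$ acts by $\pm\beta\ell^{-1}$ on the image of $\partial\kappa_j^\pm:W_\cO\to T^*/p^n$;
\item $\displaystyle\sum_{j=1}^2\partial\kappa_j^\pm(\xi_\fl)(t_j)\equiv\epsilon\,a\,(\ell^{-1}-1)\,\Delta_\fl\,P\pmod{p^n}$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Step 1: vanishing cycles.} Let $d:C^0\to C^1$ be the cochain complex of the dual graph of $\cX_s$, with coefficients in $\Lambda$ or $\Lambda^*$, and let $d^*$ be the transpose of $d$. Put $M_0=H^1(\cX_s,\Lambda^*(1))=(C^1(\Lambda^*)/dC^0(\Lambda^*))(1)$. Up to sign, the vanishing cycle sequence is
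\[
0\to M_0\to M\to C^1(\Lambda^*)\xrightarrow{d^*}C^0(\Lambda^*)=H^2(\cX_s,\Lambda^*(1))\to H^2(\bar X,\Lambda^*(1)).
\]
Since $\cY$ is smooth and proper and $i$ extends, the map $R\Gamma(\bar Y,\Lambda')\to R\Gamma(\bar X,\Lambda^*)$ factors through $R\Gamma(\cX_s,\Lambda^*)$. So a lift $\tilde\xi$ of $\xi\in W_\cO$ to relative cohomology determines a vanishing cycle $y\in C^1(\Lambda^*)$ with $d^*y=\pm\xi|_{\cX_s}$, and $(\varsigma-1)\tilde\xi$ is the variation of $y$. As $\cX$ is regular, the Picard--Lefschetz formula \cite[XV]{SGA} gives
\begin{equation}\label{PL}
(\varsigma-1)\tilde\xi=\pm[y]\in M_0.
\end{equation}

\emph{Step 2: level raising.} Let $\phi^0\in C^0(\Lambda)$ be $\phi$ on the vertices of type $0$ and zero on the others. By (X3), $\su^2$ acts on $\phi^0$ through a value of a fixed character of finite order. Having enlarged $E$ once, we can write this value as $\beta^{-2}$. Put $\phi^\pm=\phi^0\pm\beta\su\phi^0$, so that $\su\phi^\pm=\pm\beta^{-1}\phi^\pm$.

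By (X1) and admissibility, $d^*d\phi^\pm\equiv0\pmod{p^n}$. So $[y]\mapsto\langle y,d\phi^\pm\rangle$ is a well defined map $\mu_0^\pm:M_0\to\cO/p^n$. By (X3), $\Fr_\fl$ acts as $\ell^{-1}\su$ on $M_0$ and as $\su$ on $M/M_0$. Hence we may define
\[
\mu^\pm=p^b\,\mu_0^\pm\circ(\su^{-1}\Fr_\fl-1)\in\Hom(\bar M,\cO/p^n)=\bar M^*/p^n.
\]
It satisfies $\mu^\pm\circ\su=\pm\beta\mu^\pm$. Viewing $\bar M^*$ as a lattice in $H^1(\bar X,\cL)$, we also have $T_q\mu^\pm=a_q(\pi)\mu^\pm$ for all $q\notin S$ prime to $\ell$. By \eqref{PL}, \eqref{deg} and Proposition~\ref{P:map},
\begin{equation}\label{res}
\mu^\pm\bigl((\varsigma-1)\tilde\xi_\fl\bigr)=\epsilon\,p^{2b}(\ell^{-1}-1)\,\Delta_\fl\,P,\qquad|\epsilon|=e_0.
\end{equation}

\emph{Step 3: projection to $T^*$.} This is a version of \cite{BLR} with bounded error. The traces of the $R(\sigma)$ define a continuous function $\bt:G_F\to\End(\bar M_E^*)$ with $\bt(\Fr_q)=T_q$. By the Chebotarev theorem, $\bt(g)$ preserves $\bar M^*$ and $\bt(g)\mu^\pm=\tr\rho(g)\,\mu^\pm$ for all $g$.

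Fix $g_1,\dots,g_4\in G_F$ whose images span $\End(\rho)$. Let $a_0\ne0$ be the determinant of the matrix $(\tr\rho(g_rg_s))$, and let $(c_{rs})$ be its adjugate. Cramer's rule gives
\[
a_0x=\sum_{r,s}c_{rs}\tr(x\rho(g_s))\,\rho(g_r)\qquad(x\in\End T).
\]
This is a polynomial identity in five $2\times2$ matrices. So it also holds for the action of $G_F$ on $\bar M^*$, with all traces replaced by values of $\bt$. Define $\Theta^\pm:\End T\to\bar M^*/p^n$ by
\[
\Theta^\pm(x)=\sum_{r,s}c_{rs}\tr(x\rho(g_s))\,g_r\mu^\pm.
\]
Applying the identity to $\mu^\pm$ gives $\Theta^\pm(\rho(g))=a_0\,g\mu^\pm$. The $\cO$-span of $\rho(G_F)$ contains $a_0\End T$. Therefore $a_0\Theta^\pm$ is equivariant for left multiplication, and it sends $1$ to $a_0^2\mu^\pm$.

Write $\End T=T\oplus T$ with $1=(t_1,t_2)$, and let $\theta_j^\pm$ be the transposes of the two components of $a_0\Theta^\pm$. Then (2) follows from \eqref{res}, with $a=a_0^2p^{2b}$. Since $\su$ commutes with $G_F$, we have $\theta_j^\pm\circ\su=\pm\beta\theta_j^\pm$. Together with \eqref{PL} this gives (1).
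\end{proof}

\section{The arithmetic applications}

\subsection{Vanishing of Selmer groups for even $|\Sigma|$}\label{SS:even}
\begin{lem}\label{L:g0}
There is $g_0\in G_F$ that acts as $c$ on $\cK_0$, is nontrivial on $F'$, and satisfies $\gamma(g_0)\ne1$. For any such element, $\tr\rho(g_0)=0$ and $g_0-1$ is invertible on $\VV_2$.
\end{lem}
\begin{proof}
As $F'\not\subset\cK_0$, there is $h\in G_{\cK_0}$ that is nontrivial on $F'$. Then $g_0=ch$ lies in $G_{K_2}$. Inertia at $w$ fixes $\cK_0F'$, so by \eqref{chi2} we can modify $h$ to ensure that $\gamma(g_0)\ne1$.

Since $h$ is trivial on $\rho(1)\otimes\hat\chi$, the matrix $\rho(h)$ is scalar, and so $\tr\rho(g_0)=0$. By \eqref{ver}, $\det V_{\pi,\chi_2}=\cyc\gamma$. Hence $g_0^2$ acts as $\gamma(g_0)$ on $V_{\pi,\chi_2}$, and likewise as $\gamma(g_0)^{-1}$ on its conjugate.
\end{proof}

\begin{prop}\label{P:kill}
Let $s$ be a cocycle representing a class in $\Sel(F,\VV)$, and let $g$ be any element as in Lemma~\ref{L:g0}. Then $s(g)$ lies in the $(-1)$-eigenspace $\VV^-$ of $c$.
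\end{prop}
\begin{proof}
By Lemma~\ref{L:W}, after scaling we may view $s$ as a cocycle on $G_{F,S}$ with values in $N^*(1)=W_\cO\otimes T(1)$. By purity, $H^1_f(F_v,\VV)=0$ for $v\nmid p$. So we may also assume that $s$ is trivial at the infinite places and at the places of $S$ prime to $p$.

Choose primes $\fl_n\notin S$ of degree one, and Frobenius elements $\Fr_{\fl_n}$ converging to $g$ in $G_{F,S}$. Since $\cyc(g)=-1$ and $\tr\rho(g)=0$, we may assume that $\fl_n$ is $n$-admissible. Let $\kappa^\pm_{j,n}$ be the classes of Theorem~\ref{T:ERL}. By compactness we may pass to a subsequence along which $\beta$ and $\epsilon$ are constant and the following limits exist:
\[
\xi_{\fl_n}\to\xi\in W_\cO,\qquad\partial\kappa^\pm_{j,n}\to\partial_j^\pm\in N,\qquad{\rm loc}_v\kappa_{j,n}^\pm\to\kappa^\pm_{j,v}\in H^1(F_v,N)\quad(v\mid p).
\]
The right side of Theorem~\ref{T:ERL}(2) tends to $-2\epsilon a(\gamma(g)+\gamma(g)^{-1}-2)P\ne0$. So for each sign there is a $j$ with $\partial^\pm:=\partial_j^\pm\ne0$; we keep this $j$ and drop it from the notation. By Theorem~\ref{T:ERL}(1), the images of $\partial^+$ and $\partial^-$ lie in different eigenspaces of $g$. Hence they are linearly independent.

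Regard $\partial^\pm$ as linear forms on $W\otimes\rho(1)=\VV\oplus\VV_2$. They are $g$-invariant, since a residue at $\fl_n$ is a Frobenius invariant element of $N(-1)/p^n$. By Lemma~\ref{L:g0} they vanish on $\VV_2$. On the four-dimensional space $\VV$, the element $g$ acts as the involution $c$, which has trace zero. So the common kernel of $\partial^+$ and $\partial^-$ on $\VV$ is $\VV^-$. It remains to prove that $\partial^\pm(s(g))=0$.

Let $v\mid p$. We use the theorem of T.~Liu \cite{TL}: a lattice spans a semistable representation if, for every $m$, its reduction modulo $p^m$ is a quotient of two lattices in a semistable representation with Hodge--Tate weights in a fixed interval. Modulo $p^m$, the extension defined by $\kappa_v^\pm$ agrees with the one defined by $\kappa_n^\pm$ for large $n$. The latter is a quotient of the direct sum of $N$ and the extension defined by $\kappa_{\fl_n}$. By Proposition~\ref{P:local}(2), Liu's theorem applies over a finite extension of $F_v$, and so $\kappa_v^\pm\in H^1_g(F_v,N_E)$. The annihilator of $H^1_g$ is $H^1_e$ \cite[Prop.~3.8]{BK}, and $H^1_e(F_v,\VV)=H^1_f(F_v,\VV)$ by purity. Thus the local Tate pairings $\langle s,\kappa_n^\pm\rangle_v$ tend to $0$.

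The pairings at the places $v\nmid p$ other than $\fl_n$ vanish, by Proposition~\ref{P:local}(1) and our normalization of $s$. At $\fl_n$ the pairing is $\partial\kappa_n^\pm(s(\Fr_{\fl_n}))$, up to sign. The sum of all the local pairings is zero in $\cO/p^n$. In the limit we obtain $\partial^\pm(s(g))=0$.
\end{proof}

\begin{thm}\label{T:even}
Theorem~A holds when $|\Sigma|$ is even.
\end{thm}
\begin{proof}
Suppose that $s$ represents a nonzero class in $\Sel(F,\VV)=\Sel(K,V_{\pi,\chi})$. Let $\cK$ be the extension of $K'$ cut out by $\rho\oplus W\oplus\cyc$. The Lie algebra $\mathfrak g$ of $\Gal(\cK/F)$ is reductive, and $\VV$ is a semisimple $\mathfrak g$-module with $\VV^{\mathfrak g}=0$ by purity. Hence $H^1(\mathfrak g,\VV)=0$, and $H^1(\Gal(\cK/F),\VV)=0$ by Lazard's comparison theorem. So $s(G_\cK)$ spans a nonzero subrepresentation $\VV_1\subset\VV$.

Apply Proposition~\ref{P:kill} to $g_0$ and to $hg_0$ for $h\in G_\cK$. Since $s(hg_0)=s(h)+s(g_0)$, we get $\VV_1\subset\VV^-$.

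In $\VV=\rho(1)\otimes I$, the element $c$ has eigenvalues $1,-1$ on both factors. So the plane $\VV^-$ contains exactly two lines of pure tensors. Either $\VV_1$ is a line, or $\VV_1=\VV^-$ and $G_F$ permutes these two lines. In both cases an open subgroup containing $c$ stabilizes a line in $\VV$. This gives a de Rham character of weight $-1$ of a number field with a real place. But every algebraic Hecke character of such a field is a finite order character times a power of the norm, and has even weight. This is a contradiction.
\end{proof}

\subsection{Proofs of the main results}
The proof of the next result is given in \S\ref{S:twist}.

\begin{thm}\label{T:twist}
Suppose that $\Sigma\ne\emptyset$ and $L(\half,\pi_K\otimes\chi)\ne0$. There is a totally positive nonsquare $a\in F$, with quadratic character $\eta_a$, such that $L(\half,(\pi\otimes\eta_a)_K\otimes\chi)\ne0$.
\end{thm}

\begin{proof}[Proof of Theorem~A]
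By Theorem~\ref{T:even} we may assume that $|\Sigma|$ is odd. Take $a$ as in Theorem~\ref{T:twist}, and base change $(\pi,\chi)$ to the totally real field $F(\sqrt a)$. The new central value is a product of two nonzero values, and the new set $\Sigma$ has twice as many elements. Theorem~\ref{T:even} gives $\Sel(K(\sqrt a),V_{\pi,\chi})=0$, and restriction to this group is injective.
\end{proof}

\begin{proof}[Proof of Corollary~B]
At each infinite place $\Pi$ has parameter $(z/|z|)^{x}\oplus(z/|z|)^{y}$, with $x\ne y$ odd. The restriction of $\omega_\Pi$ to $\A_F^\times$ is trivial on norms and totally even, so it is trivial. By Hilbert's Theorem~90, $\omega_\Pi=\chi/\chi^c$ for a Hecke character $\chi$. This prescribes $\chi$ only on classes of norm one. The identity component of $C_F$ is torsion-free, so we may take $\chi$ trivial on it. Then $\Pi\otimes\chi^{-1}$ is Galois invariant, and it is the base change of a cusp form $\pi$ with $k_v=1+|x-y|/2$. As $m_v=(x+y)/2\equiv k_v\pmod 2$, the character $\omega_\pi\chi|_{\A_F^\times}$ is totally even. It is trivial on norms, so \eqref{SD} holds and Theorem~A applies.
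\end{proof}

Corollary~C follows from Theorem~A and Lemma~\ref{L:nonvan}, by letting $\lambda$ vary.

\section{Nonvanishing of a quadratic twist}\label{S:twist}

In this section we prove Theorem~\ref{T:twist}. The idea is that the Fourier coefficients of a tempered metaplectic cusp form cannot be supported on a single square class. For $\Mp_2$ this is classical, and Munshi \cite{Mu} used a related argument for pairs of elliptic newforms. We work on the double cover $\Mp_4$ of ${\rm Sp}_4$. We no longer use the notation of \S\S3--6; in particular $\psi$ is now a nontrivial character of $F\backslash\A_F$.

\subsection{Descent}
Let $\Xi$ be the automorphic induction of $\pi_K\otimes\chi$ to $\GL_4(\A_F)$. At a place of $\Sigma$ its four exponents $\pm m_v\pm(k_v-1)$ are distinct. If $\pi_K$ is cuspidal, then $\Xi$ is therefore cuspidal, and
\[
L^S(s,\Xi,\wedge^2)=\zeta_F^S(s)\,L^S(s,{\rm Ad}\,\pi\otimes\eta_{K/F})\,L^S(s,\chi/\chi^c)
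\]
has a pole at $s=1$. Otherwise $\Xi$ is the sum of two distinct cuspidal representations of ${\rm PGL}_2$. In both cases $\Xi$ and its quadratic twists are sums of distinct cuspidal representations of symplectic type.

Let $\alpha=e_1-e_2$ and $\beta=2e_2$ be the simple roots of ${\rm Sp}_4$. For $a\in F^\times$, let $W^a$ be the Whittaker coefficient for the character $\psi(n_\alpha+an_\beta)$. We normalize the root coordinates so that $W^a\ne0$ means genericity with respect to $\psi_a=\psi(a\,\cdot)$. We use the following theorem (\cite[Ch.~3, 11]{GRS}, \cite{Fu}, \cite{CKPS}; see also the introduction of \cite{LM}).
\begin{itemize}
\item[(D)] Let $\Xi$ be a sum of distinct cuspidal representations of symplectic type. Then $L(\half,\Xi)\ne0$ if and only if $\Xi$ is the weak $\psi$-lift of an irreducible genuine $\psi$-generic cuspidal representation $\tilde\pi$ of $\Mp_4(\A_F)$. Every such $\tilde\pi$ corresponds, under the $\psi$-theta correspondence, to a generic cuspidal representation of split $\SO_5$ that lifts to $\Xi$ at the unramified and archimedean places.
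\end{itemize}
Fix such a $\tilde\pi$ for our $\Xi$. Its weak $\psi_a$-lift is $\Xi\otimes\eta_a$. So $W^a\ne0$ on $\tilde\pi$ implies $L(\half,\Xi\otimes\eta_a)\ne0$, and Theorem~\ref{T:twist} follows from the next two statements.

\begin{lem}
If $W^a\ne0$ on $\tilde\pi$, then $a$ is totally positive.
\end{lem}
\begin{proof}
Let $v$ be a real place. The parameter of $\Xi_v$ is a sum of two irreducible symplectic representations, so it is unchanged by the sign twist. Let $\sigma_v$ be the unique generic representation of $\SO(3,2)$ with this parameter. It is a discrete series or a limit of discrete series, and it is isomorphic to its complex conjugate. By (D), $\tilde\pi_v=\theta_\psi(\sigma_v)$, which is again a discrete series or a limit of discrete series \cite{AB}.

If $a$ is negative at $v$, then (D) for $\psi_a$ gives $\tilde\pi_v=\theta_{\bar\psi}(\sigma_v)$, the complex conjugate of $\tilde\pi_v$. But conjugation replaces the positive system defining $\tilde\pi_v$ by its negative. These two systems are not conjugate under the Weyl group of ${\rm U}(2)$, so they define different representations. This is a contradiction.
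\end{proof}

\subsection{A second square class}
\begin{prop}
There is a nonsquare $a$ such that $W^a\ne0$ on $\tilde\pi$.
\end{prop}
\begin{proof}
Suppose not. We shall obtain a local functional equation and contradict it with the spherical vector.

\emph{Step 1: three Fourier coefficients.} Let $C$ be the product of the root groups of $\alpha$ and $2\alpha+\beta$, with the character $\psi(n_\alpha)$. Let $U_+=\{u_+(r)\}$ and $U_-=\{u_-(r)\}$ be the root groups of $\alpha+\beta$ and $-\beta$. They normalize $C$ and its character. The commutator of $u_+(r)$ and $u_-(r')$ lies in $C$, and the character takes the value $\psi(\pm rr')$ on it. For $\varphi\in\tilde\pi$, let $\varphi_C$ and $\varphi_\pm$ be the coefficients along $C$ and $CU_\pm$, the character being trivial on $U_\pm$. Fourier expansion gives
\begin{equation}\label{exch}
\varphi_C(g)=\sum_{r\in F}\varphi_+(u_-(r)g)=\sum_{r\in F}\varphi_-(u_+(r)g).
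\end{equation}
Let $t(a)$ be the torus element with $e_1=e_2=a$. Expand $\varphi_+$ along the root $\beta$. The constant term vanishes by cuspidality, so our assumption gives
\begin{equation}\label{one}
\varphi_+(g)=\sum_{a\in F^\times/\pm1}W^1_\varphi(t(a)g).
\end{equation}
The reflection in $e_1+e_2$ has a representative $\mathbf w\in{\rm Sp}_4(\Z)$ that normalizes $CU_-$, preserves its character, and inverts $t(a)$. Thus $\varphi_-(\mathbf wg)=\varphi_-(g)$.

\emph{Step 2: passage to one place.} The coefficient $W^1$ is factorizable, by local uniqueness \cite{Sz}. Let $v$ be a finite place at which all the data are unramified, with large residue field of order $q$. For $x\in\tilde\pi_v$ let $W_x$ be its local Whittaker function. For a lift $t$ of $t(a)$, $a\in F_v^\times$, put
\[
f_x(t)=\int_{F_v}W_x(u_-(r)t)\,dr=|a|^{-2}\int_{F_v}W_x(t\,u_-(r))\,dr.
\]
The integrand has compact support, because $x$ is fixed by an open subgroup of $U_+(F_v)$. For $*\in\{C,+,-\}$, let $\cN_*$ be the space of $x\in\tilde\pi_v$ such that $(x\otimes y)_*(1)=0$ for all smooth vectors $y$ away from $v$. We claim that
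\begin{equation}\label{ker}
\cN_-=\{x:f_x=0\}.
\end{equation}

First, $x\in\cN_+$ if and only if $W_x$ vanishes on all lifts of the $t(a)$. One direction is clear from \eqref{one}. For the other, take Fourier coefficients along $\beta$, using that the adeles away from $v$ are dense in $F\backslash\A_F$ and that $F^\times$ is dense in $F_v^\times$.

Call $x$ \emph{adapted} if, for some fractional ideal $\mathfrak a$, its image in the twisted Jacquet module of $C$ is fixed by $u_-(\mathfrak a)$ and $u_+(\mathfrak a^{-1})$. For adapted $x$, the commutator relation gives
\begin{equation}\label{adapt}
f_x(t)={\rm vol}(\mathfrak a)\,|a|^{-2}\,W_x(t).
\end{equation}
It also shows that, when $g_v=1$, only $r\in\mathfrak a$ contribute to the first sum in \eqref{exch}, and only $r\in\mathfrak a^{-1}$ to the second. For these $r$ the component at $v$ acts trivially. So $x\in\cN_\pm$ implies $x\in\cN_C$. The converse follows by integrating $\varphi_C$ over $U_\pm$, using a fundamental domain that is small at $v$. Thus \eqref{ker} holds for adapted vectors. Averaging any $x$ over a large compact subgroup of $U_-(F_v)$ makes it adapted and changes neither $f_x$ nor $(x\otimes y)_-(1)$. This proves \eqref{ker}. In particular,
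\begin{equation}\label{wst}
f_x=0\ \Longrightarrow\ f_{\mathbf wx}=0.
\end{equation}

\emph{Step 3: the spherical vector.} Fix a lift $\bt$ of $t(\varpi_v)$, and put $Z(x,Y)=\sum_{n\in\Z}f_x(\bt^n)Y^n$. By (G), the Satake parameters $\alpha_1^{\pm1},\alpha_2^{\pm1}$ have absolute value one. The value $W_x(\bt^n)$ vanishes for $n\ll0$. For $n\gg0$ it depends only on the image of $x$ in the Jacquet module of the Siegel parabolic, on which the eigenvalues of $\bt$ have absolute value $q^{-3}$. By \eqref{adapt}, $Z(x,Y)$ converges for $0<|Y|<q$.

Let $x_0$ be the spherical vector with $W_{x_0}(1)=1$, and let $s_{(i,j)}$ be the Weyl characters of ${\rm Sp}_4(\C)$ at the Satake parameter. The formula of Bump, Friedberg and Hoffstein \cite[Thm.~1.2]{BFH} reads, on these elements,
\[
W_{x_0}(\bt^n)=\zeta^nq^{-3n}\bigl(s_{(n,n)}\mp q^{-1/2}s_{(n,n-1)}+q^{-1}s_{(n-1,n-1)}\bigr)\qquad(n\ge0).
\]
Here terms with a negative index are zero. The root of unity $\zeta$ and the sign depend on conventions and will not matter. Put $\lambda=s_{(1,0)}$ and $Q(X)=\prod(1-\alpha_1^{\pm1}\alpha_2^{\pm1}X)$. We have the classical identities
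\[
\sum_{n\ge0}s_{(n,n)}X^n=\frac{1+X}{Q(X)},\qquad\sum_{n\ge1}s_{(n,n-1)}X^n=\frac{\lambda X}{Q(X)}.
\]
Hence $Z(x_0,Y)=A(Y)/B(Y)$, where, with $X=\zeta Y/q$,
\[
A(Y)=(1+X)(1+q^{-1}X)\mp q^{-1/2}\lambda X,\qquad B(Y)=Q(X).
\]
The roots of $B$ have absolute value $q$. Since $|\lambda|\le4$, the roots of $A$ have absolute values $q(1+o(1))$ and $q^2(1+o(1))$ as $q\to\infty$. Let $Y_0$ be the larger one.

There is a vector $x_1$ with $f_{x_1}=f_{x_0}$ for $|a|=1$ and $f_{x_1}=0$ elsewhere. To obtain it, integrate $x_0$ against a suitable Schwartz function on the root group of $\beta$, average over a large compact subgroup of $U_+(F_v)$, and use \eqref{adapt}. Since $Z(\bt^{-1}x,Y)=YZ(x,Y)$, the vector
\[
x=B(\bt^{-1})x_0-A(\bt^{-1})x_1
\]
has $f_x=0$. We have $\mathbf wx_0=x_0$ and $\mathbf w\bt\mathbf w^{-1}=\epsilon\bt^{-1}$ for a sign $\epsilon$. So \eqref{wst} gives
\[
B(\epsilon Y^{-1})\,\frac{A(Y)}{B(Y)}=A(\epsilon Y^{-1})\,Z(\mathbf wx_1,Y)\qquad(0<|Y|<q).
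\]
At $Y=\epsilon Y_0^{-1}$ the right side vanishes and the left side does not. This contradiction proves the proposition, and with it Theorem~\ref{T:twist}.
\end{proof}

\begin{thebibliography}{BLGGT}
\bibitem[AB]{AB} J.~Adams and D.~Barbasch, \emph{Genuine representations of the metaplectic group}, Compositio Math. 113 (1998).
\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[Be]{Be} L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem[BD]{BD} M.~Bertolini and H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).
\bibitem[BK]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, 1990.
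\bibitem[BLR]{BLR} N.~Boston, H.~Lenstra and K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem[BZ]{BZ} J.-F.~Boutot and T.~Zink, \emph{On the $p$-adic uniformization of quaternionic Shimura curves}, arXiv:2212.06822.
\bibitem[BFH]{BFH} D.~Bump, S.~Friedberg and J.~Hoffstein, \emph{$p$-adic Whittaker functions on the metaplectic group}, Duke Math. J. 63 (1991).
\bibitem[BS]{BS} A.~Burungale and M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems II}, arXiv:2612.04472.
\bibitem[Ca]{Ca} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[Car]{Car} H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'ENS 19 (1986).
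\bibitem[CD]{CD} F.~Castella and K.~T.~Do, \emph{Diagonal cycles and anticyclotomic Iwasawa theory of modular forms}, arXiv:2303.06751.
\bibitem[CH]{CH} F.~Castella and M.-L.~Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018).
\bibitem[Chi]{Chi} M.~Chida, \emph{Selmer groups and central values of $L$-functions for modular forms}, Ann. Inst. Fourier 67 (2017).
\bibitem[CKPS]{CKPS} J.~Cogdell, H.~Kim, I.~Piatetski-Shapiro and F.~Shahidi, \emph{On lifting from classical groups to $\GL_N$}, Publ. Math. IH\'ES 93 (2001).
\bibitem[DLLZ]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[Do]{Do} K.~T.~Do, \emph{Euler systems for self-dual Hecke characters over biquadratic fields with applications}, arXiv:2610.28196.
\bibitem[Fu]{Fu} M.~Furusawa, \emph{On the theta lift from $\SO_{2n+1}$ to $\widetilde{\rm Sp}_n$}, J. reine angew. Math. 466 (1995).
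\bibitem[GRS]{GRS} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[Ic]{Ic} A.~Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. 145 (2008).
\bibitem[KLZ]{KLZ} G.~Kings, D.~Loeffler and S.~Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).
\bibitem[Ki]{Ki} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Ko]{Ko} S.~Kobayashi, \emph{A $p$-adic interpolation of generalized Heegner cycles and integral Perrin-Riou twist I}, Ann. Math. Qu\'ebec 47 (2023).
\bibitem[LM]{LM} E.~Lapid and Z.~Mao, \emph{Whittaker--Fourier coefficients of cusp forms on $\widetilde{\rm Sp}_n$: reduction to a local statement}, arXiv:1401.0198.
\bibitem[LZ]{LZ} R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).
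\bibitem[LiT]{TL} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem[LiY]{YL} Y.~Liu, \emph{Hirzebruch--Zagier cycles and twisted triple product Selmer groups}, Invent. Math. 205 (2016).
\bibitem[Lo]{Lo} T.~Lovering, \emph{Integral canonical models for automorphic vector bundles of abelian type}, Algebra Number Theory 11 (2017).
\bibitem[Ma]{Ma} P.~Magrone, \emph{Generalized Heegner cycles and $p$-adic $L$-functions in a quaternionic setting}, Ann. Sc. Norm. Super. Pisa 23 (2022).
\bibitem[Mu]{Mu} R.~Munshi, \emph{A note on simultaneous nonvanishing twists}, J. Number Theory 132 (2012).
\bibitem[Ne1]{Ne1} J.~Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).
\bibitem[Ne2]{Ne2} J.~Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'ENS 51 (2018).
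\bibitem[Pe]{Pe} H.~Peng, \emph{On the Beilinson--Bloch--Kato conjecture for polarized motives}, arXiv:2509.18615.
\bibitem[Pr]{Pr} D.~Prasad, \emph{Trilinear forms for representations of $\GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).
\bibitem[PS]{PS} D.~Prasad and R.~Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. reine angew. Math. 616 (2008).
\bibitem[Re]{Re} H.~Reimann, \emph{The semi-simple zeta function of quaternionic Shimura varieties}, Lecture Notes in Math. 1657, 1997.
\bibitem[SGA7]{SGA} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, 1973.
\bibitem[So]{So} C.~Sorensen, \emph{A patching lemma}, in Shimura varieties, London Math. Soc. Lecture Note Ser. 457, 2020.
\bibitem[Sw]{Sw} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
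\bibitem[Sz]{Sz} D.~Szpruch, \emph{Uniqueness of Whittaker model for the metaplectic group}, Pacific J. Math. 232 (2007).
\bibitem[TX]{TX} Y.~Tian and L.~Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compositio Math. 152 (2016).
\bibitem[Va]{Va} Y.~Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).
\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).
\bibitem[YZZ]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies 184, 2013.
\end{thebibliography}
\end{document}
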